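\documentclass{amsart}

\usepackage[all]{xy}
\usepackage{amssymb}

\newcommand{\colim}{\operatornamewithlimits{colim}}
\newcommand{\hocolim}{\operatornamewithlimits{hocolim}}
\newcommand{\holim}{\operatornamewithlimits{holim}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\newtheorem*{theorem}{Theorem}

\begin{document}
\title{Orbit Spaces of Infinite-Dimensional Absolute Retracts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Descent and the filtration of a space by its fixed sets are used to show that every non-trivial compact Lie group acts on the Hilbert cube with an orbit space that is neither contractible nor an absolute neighborhood retract. This settles the infinite-dimensional case of Conner's problem. A related construction gives a negative answer to Jaworowski's problem for metrizable spaces.
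\end{abstract}

\maketitle

\section{Introduction}

In~\cite{conner}, Conner studied the problem of whether the orbit space $X/G$ of an action of a compact Lie group $G$ on an absolute retract (AR) $X$ must again be an absolute retract. For finite groups acting on finite-dimensional compacta, this is a theorem of Floyd~\cite{floyd}. For compact Lie groups acting on finite-dimensional compacta with finitely many orbit types, it follows from Oliver's proof of the Conner Conjecture~\cite{oliver}. Two partial results hold in all dimensions. If $X$ is compact, then $X/G$ has trivial reduced \v{C}ech cohomology~\cite{oliver}, and if $X$ is an {\it equivariant} absolute retract, then $X/G$ is an AR~\cite{antonyan}. To our knowledge, the problem itself has remained open, even for involutions of the Hilbert cube $Q$. Accounts of this circle of problems can be found in~\cite{west, survey}. Our purpose is to show that the answer is no for every non-trivial group.

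\begin{theorem}
Let $G$ be a non-trivial compact Lie group, and let $p$ be a prime such that $G$ has an element of order $p$. Then there is an action of $G$ on the Hilbert cube $Q$ with the following properties.
\begin{enumerate}
\item[1.] The reduced mod $p$ complex $K$-theory of the orbit space is given by $\widetilde K^n(Q/G;\mathbb{Z}/p)\cong(\mathbb{Z}/p)^{p-1}$ for every $n$.
\item[2.] $Q/G$ is not contractible, and does not have trivial shape.
\item[3.] $Q/G$ is not an absolute neighborhood retract (ANR).
\end{enumerate}
\end{theorem}

The method resembles Rosenthal's proof that the Baum-Connes map is split injective for groups with a suitable compactification~\cite{rosenthal}, which builds on the work of Carlsson and Pedersen~\cite{cp}. One step in that proof is descent: an equivariant theory is compared with homotopy fixed sets, which only see the underlying homotopy type. The other is to filter a contractible compactum by conjugacy classes of fixed sets, so that its equivariant $K$-homology can be computed from orbit spaces. Our computation goes in the opposite direction. If a group $G$ of order $p$ acts on a contractible compactum $X$, then the filtration has a single step, and it gives the diagram
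\[ \xymatrix{
K^*(X/G,X^G) \ar[d]_{\cong} \ar[r] & \widetilde K^*(X/G) \ar[d] \ar[r] & \widetilde K^*(X^G) \ar[d] \\
K^*_G(X,X^G) \ar[r] & \widetilde K^*_G(X) \ar[r] & \widetilde K^*(X^G)\otimes R(G). } \]
With $\mathbb{Z}/p$ coefficients, descent shows that the middle term of the bottom row is zero. The $K$-theory of the orbit space therefore consists of $p-1$ copies of the $K$-theory of the fixed set. By Smith theory, the fixed set is acyclic in mod $p$ \v{C}ech cohomology, and in finite dimensions this ends the matter. But Taylor's counterexample in shape theory~\cite{taylor} uses an acyclic compactum whose $K$-theory is not zero. We realize such a compactum as a fixed set.

The same two steps prove a positive result. If a finite group $G$ acts on a compactum $X$, and all of the fixed sets $X^H$ are acyclic for a given cohomology theory, then so is $X/G$ (Theorem~\ref{filtration}). Thus the $K$-theory in the main theorem can only come from a fixed set.

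This leads to a second problem. Jaworowski showed that, among locally compact, separable, finite-dimensional metrizable $G$-spaces with finitely many orbit types, the equivariant ARs are those whose fixed sets are all ARs~\cite{jaworowski}. {\it Jaworowski's problem} asks whether this is true of all metrizable $G$-spaces with finitely many orbit types (see~\cite{survey}). Theorem~\ref{jaw} shows that it is false for every non-trivial compact Lie group. In particular, there is an involution of Hilbert space with exactly one fixed point whose orbit space is not an ANR. These examples are not locally compact, and we do not settle Jaworowski's problem for compact spaces. By~\cite{ww}, that case includes Anderson's conjecture that all involutions of $Q$ with exactly one fixed point are conjugate.

Section 2 collects what is needed about absolute retracts, the cohomology of compacta, homotopy fixed sets and equivariant $K$-theory. Section 3 contains the two computations of the cohomology of an orbit space, and a reduction to groups of prime order. The main theorem is proven in Section 4, and Jaworowski's problem is treated in Section 5.

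\section{Preliminaries}

\subsection{Absolute Retracts}

A {\it compactum} is a compact metrizable space. The terms AR and ANR refer to the class of metrizable spaces. We use the following standard facts~\cite{hu}. Being an ANR is a local property, and it passes to retracts. A union of two closed ANRs whose intersection is an ANR is again an ANR. Every ANR is locally contractible, and the ARs are the contractible ANRs. We also need four deeper results.
\begin{enumerate}
\item[(R1)] If $A\subset(0,1)^{\infty}\subset Q=[0,1]^{\infty}$ is a compactum of trivial shape, then $Q-A$ is homeomorphic to the complement of a point in $Q$. This is a case of Chapman's Complement Theorem~\cite{chapman}. Taking one-point compactifications gives $Q/A\cong Q$.
\item[(R2)] If $X$ is a compact AR, then $X\times Q\cong Q$. This is due to Edwards and Chapman~\cite{chapman}.
\item[(R3)] If $X$ is a separable, completely metrizable AR, then $X\times\ell_2\cong\ell_2$~\cite{torunczyk}.
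\item[(R4)] Every compact ANR is homotopy equivalent to a finite complex~\cite{west77}.
\end{enumerate}
An inverse limit of finite complexes with null-homotopic bonding maps has trivial shape.

The next lemma is a special case of a theorem of Kruse and Liebnitz~\cite{kl}. Since the proof is short, we give it.

\begin{lem}\label{point}
Let $Y$ be a metric space, and let $y_0\in Y$. If $Y-\{y_0\}$ is an ANR, and there is a contraction $\Phi:Y\times[0,1]\to Y$ from the identity to $y_0$ that keeps $y_0$ fixed, then $Y$ is an AR.
\end{lem}

\begin{proof}
Let $A$ be a closed subset of a metric space $Z$, and let $f:A\to Y$ be a map. Put $A_0=f^{-1}(y_0)$, $A_1=A-A_0$ and $Z_1=Z-A_0$. For $a\in A_1$, let $\epsilon(a)=\min\{1,d(a,A_0)\}$. Extend $f|_{A_1}$ to a map $g:N\to Y-\{y_0\}$, where $N$ is open in $Z_1$. After shrinking $N$, we may assume that for every $z\in N$ there is an $a\in A_1$ with
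\[ d(z,a)<\epsilon(a)/2 \quad\text{and}\quad d(g(z),f(a))<\epsilon(a). \]
Suppose that $z_n\in N$ converges to $a_0\in A_0$, and let $a_n$ be the corresponding points of $A_1$. Then $\epsilon(a_n)\leq d(z_n,a_0)+\epsilon(a_n)/2$. Hence $\epsilon(a_n)\to0$, $a_n\to a_0$ and $g(z_n)\to y_0$.

Choose a map $\phi:Z_1\to[0,1]$ that is $0$ on $A_1$ and $1$ on a neighborhood of $Z_1-N$. Define $F(z)=\Phi(g(z),\phi(z))$ for $z\in N$, and $F(z)=y_0$ otherwise. Then $F$ extends $f$ and is continuous on $Z_1$. It is continuous at the points of $A_0$ by the previous paragraph and the compactness of $[0,1]$.
\end{proof}

\subsection{Cohomology of Compacta}

Let $E$ be a spectrum. Write a pointed compactum $X$ as the inverse limit of a sequence of finite pointed complexes $X_i$, and set
\[ \widetilde E^*(X)=\colim_i\widetilde E^*(X_i). \]
This \v{C}ech extension of $E$ does not depend on the sequence, and is a shape invariant. It takes inverse limits to direct limits. For a closed subset $A$, there is a long exact sequence relating $\widetilde E^*(X/A)$, $\widetilde E^*(X)$ and $\widetilde E^*(A)$, and there is a Mayer-Vietoris sequence for a cover by two closed subsets. We call $X$ {\it $E$-acyclic} if it is non-empty and $\widetilde E^*(X)=0$. A compactum of trivial shape is $E$-acyclic for every $E$.

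For the complex $K$-theory spectrum, this gives the usual $K$-theory of compact spaces. Let $M_p=S^1\cup_pe^2$, and define $\widetilde K^n(X;\mathbb{Z}/p)=\widetilde K^n(X\wedge M_p)$. There is an exact sequence
\begin{equation}\label{coeff}
\widetilde K^n(X)\xrightarrow{p}\widetilde K^n(X)\to\widetilde K^n(X;\mathbb{Z}/p)\to\widetilde K^{n+1}(X)\xrightarrow{p}\widetilde K^{n+1}(X).
\end{equation}

\subsection{Homotopy Fixed Sets}

Let $G$ be a finite group, and let $F$ be a spectrum with $G$-action. There is a natural {\it norm map} $F_{hG}\to F^{hG}$ from the homotopy orbits to the homotopy fixed set. It is an equivalence if $F$ is induced from the trivial group, and hence if $F$ is built from finitely many such spectra by cofiber sequences~\cite[Section I.3]{ns}. Homotopy orbits commute with homotopy colimits, and $F_{hG}$ is contractible if the underlying spectrum of $F$ is contractible.

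\subsection{Equivariant $K$-Theory}

For a finite group $G$ and a locally compact $G$-space $U$, let $K_G^*(U)$ denote equivariant $K$-theory with compact supports. It is a module over the representation ring $R(G)$. For a pointed compact $G$-space, $\widetilde K^*_G(X)=K^*_G(X-\{*\})$. The following facts are in~\cite{segal}.
\begin{enumerate}
\item[(K1)] A closed invariant subset and its complement give a long exact sequence. The natural map $\pi^*:K^*(U/G)\to K^*_G(U)$ is compatible with these sequences.
\item[(K2)] If the action is free, then $\pi^*$ is an isomorphism. If the action is trivial, then $K^*_G(U)=K^*(U)\otimes R(G)$ and $\pi^*(x)=x\otimes1$.
\item[(K3)] Let $\lambda$ be a one-dimensional complex representation with unit circle $S(\lambda)$. The Thom isomorphism gives a long exact sequence
\[ \dotsb\to K^n_G(U)\xrightarrow{1-\lambda}K^n_G(U)\to K^n_G(U\times S(\lambda))\to K^{n+1}_G(U)\to\dotsb. \]
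\end{enumerate}

\section{Key Facts}

\subsection{Filtering by Conjugacy Classes of Fixed Sets}

We begin with the actions that occur as layers of the filtration.

\begin{prop}\label{free}
Let a finite group $G$ act on a pointed compactum $X$, freely away from the base point. If $X$ is $E$-acyclic, then so is $X/G$.
\end{prop}

\begin{proof}
We first approximate $X$ by finite complexes of the same kind. Let $C=(G\times[0,1])/(G\times0)$ be the cone on $G$. Choose a countable basis of $X-\{*\}$ consisting of open sets $O$ with $gO\cap O=\emptyset$ for $g\neq1$. For each such $O$, choose a map $\phi:X\to[0,1]$ that is positive exactly on $O$. Define an equivariant map $X\to C$ by sending $gx$ to $(g,\phi(x))$ for $x\in O$, and all other points to the cone point. These maps separate points, so they embed $X$ in $C^{\infty}$.

Divide each arm of $C$ into $2^i$ equal intervals, and give $C^i$ the product cell structure. Let $X_i$ be the union of the closed cells that meet the image of $X$ in $C^i$. Then $X_i$ is a finite $G$-CW complex that is free away from the base point, and the projection $C^{i+1}\to C^i$ maps $X_{i+1}$ into $X_i$. Furthermore, $X=\lim_iX_i$ and $X/G=\lim_iX_i/G$.

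Let $F_i$ be the spectrum of pointed maps from $X_i$ to $E$, with the $G$-action coming from $X_i$. Since $X_i$ is free away from the base point, $\widetilde E^n(X_i/G)=\pi_{-n}(F_i^{hG})$. For the same reason, $F_i$ is built from finitely many induced spectra, so its norm map is an equivalence. Therefore
\[ \widetilde E^n(X/G)\cong\colim_i\pi_{-n}(F_i^{hG})\cong\colim_i\pi_{-n}\big((F_i)_{hG}\big)\cong\pi_{-n}\big((\hocolim_iF_i)_{hG}\big). \]
The homotopy groups of $\hocolim_iF_i$ are the groups $\widetilde E^*(X)$, which vanish.
\end{proof}

\begin{theo}\label{filtration}
Let a finite group $G$ act on a compactum $X$. If $X^H$ is $E$-acyclic for every subgroup $H$ of $G$, then $X/G$ is $E$-acyclic.
\end{theo}

\begin{proof}
Choose a base point in $X^G$. Every non-empty union of fixed sets is $E$-acyclic. This follows by induction on the number of fixed sets, using the Mayer-Vietoris sequence and the identity $X^H\cap X^{H'}=X^{\langle H,H'\rangle}$.

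Let $G=H_0,H_1,\dots,H_m=1$ represent the conjugacy classes of subgroups, listed so that their orders do not increase. As in~\cite{rosenthal}, set
\[ Z_k=\bigcup_{j\leq k}\ \bigcup_{g\in G}X^{gH_jg^{-1}}. \]
Then $Z_0=X^G$, $Z_m=X$, and $Z_k-Z_{k-1}$ consists of the points whose isotropy group is conjugate to $H_k$.

For $k\geq1$, let $S_k$ be the union of the fixed sets of the subgroups that properly contain $H_k$. Both $X^{H_k}$ and $S_k$ are $E$-acyclic, and therefore so is $X^{H_k}/S_k$. The group $W_k=N_G(H_k)/H_k$ acts on this quotient, freely away from the base point. The natural map
\[ (X^{H_k}/S_k)/W_k\to(Z_k/G)\big/(Z_{k-1}/G) \]
is a continuous bijection of compacta. By Proposition~\ref{free}, its target is $E$-acyclic. Since $Z_0/G=X^G$ is $E$-acyclic, induction on $k$ finishes the proof.
\end{proof}

\begin{coro}\label{steenrod}
Let a finite group $G$ act on a compactum $X$. If every $X^H$ is acyclic for all spectra, then the reduced Steenrod homology of $X/G$ with coefficients in any spectrum is zero.
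\end{coro}

\begin{proof}
Write $X/G$ as an inverse limit of finite complexes $L_i$. Applying Theorem~\ref{filtration} with $E=\Sigma^{\infty}L_i$ shows that $L_j\to L_i$ is stably null-homotopic for some $j>i$. Hence $\holim_i(L_i\wedge E')$ is contractible for every spectrum $E'$. Its homotopy groups are the Steenrod homology groups in question.
\end{proof}

\subsection{Groups of Prime Order}

For the rest of this subsection, $G$ has prime order $p$. In $K$-theory, the orbit space can be computed with no assumption on the fixed set. The descent step is the following form of the argument behind the Atiyah-Segal completion theorem. With finite coefficients, it only needs the $1$-skeleton of $EG$.

\begin{lem}\label{descent}
Let $X$ be a pointed compact $G$-space with $\widetilde K^*(X)=0$. Then $\widetilde K^*_G(X\wedge M_p)=0$, where $G$ acts trivially on $M_p$.
\end{lem}

\begin{proof}
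Let $U=X-\{*\}$, and let $\lambda$ be a faithful character of $G$. The circle $S(\lambda)$ contains a free orbit whose complement is $G\times\mathbb{R}$. By (K2),
\[ K^*_G(U\times G)=K^*(U)=0\quad\text{and}\quad K^*_G(U\times G\times\mathbb{R})=K^*(U\times\mathbb{R})=0. \]
Thus $K_G^*(U\times S(\lambda))=0$ by (K1), and $1-\lambda$ acts bijectively on $K^*_G(U)$ by (K3). Since $\lambda^p=1$, the binomial theorem shows that $(1-\lambda)^p\in pR(G)$. Hence $p$ acts bijectively on $K^*_G(U)$. The lemma now follows from the equivariant version of the sequence~\eqref{coeff}.
\end{proof}

\begin{theo}\label{formula}
Let $G$ act on a pointed compactum $X$ with $\widetilde K^*(X)=0$. Then, for every $n$,
\[ \widetilde K^{n+1}(X/G;\mathbb{Z}/p)\cong\widetilde K^n(X^G;\mathbb{Z}/p)^{p-1}. \]
\end{theo}

\begin{proof}
Let $X'=X\wedge M_p$, let $A=X^G\wedge M_p$ be its fixed set, and let $U=X'-A$. The action on $U$ is free, and $X'/G=(X/G)\wedge M_p$. By (K1) and (K2), there is a commutative square
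\[ \xymatrix{
\widetilde K^n(A) \ar[d]_{x\mapsto x\otimes1} \ar[r]^-{\partial} & K^{n+1}(U/G) \ar[d]^{\cong} \\
\widetilde K^n(A)\otimes R(G) \ar[r]^-{\partial_G} & K^{n+1}_G(U). } \]
By Lemma~\ref{descent}, $\partial_G$ is an isomorphism. The group $R(G)$ is free abelian of rank $p$, and has a basis containing $1$. Therefore $\partial$ is injective in every degree, and its cokernel is $\widetilde K^n(A)^{p-1}$. The exact sequence of the pair $(X'/G,A)$ identifies this cokernel with $\widetilde K^{n+1}(X'/G)$.
\end{proof}

\subsection{Passing to Larger Groups}

Every non-trivial compact Lie group has a subgroup of prime order. The next lemma transfers examples from the subgroup to the group.

\begin{lem}\label{induce}
Let $G$ be a compact Lie group, and let $H$ be a subgroup of prime order. Let $H$ act on a separable, completely metrizable AR, $Y$, with a fixed point $y_0$. Then there is a separable, completely metrizable $G$-space $X$, with at most three orbit types, such that
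\begin{enumerate}
\item[(i)] $X$ is an AR, and is compact if $Y$ is compact;
\item[(ii)] $X/G$ is obtained from $Y/H$ by attaching an arc at one of its endpoints;
\item[(iii)] if $Y^H=\{y_0\}$, then $X^L$ is an AR for every closed subgroup $L$ of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
The projection $G\times_HY\to G/H$ is a locally trivial bundle over a closed manifold, and its fiber is an AR. Thus $G\times_HY$ is an ANR, and the section $gH\mapsto[g,y_0]$ is a homotopy equivalence. Let $X$ be obtained from $G\times_HY$ by attaching the cone on $G/H$ along this section. Then $X$ is an ANR that deformation retracts to the cone, which proves (i). Part (ii) holds because $(G\times_HY)/G=Y/H$. The isotropy groups are conjugate to $G$, $H$ or $1$.

Suppose that $Y^H=\{y_0\}$. Then $X$ is the union of the cone and a set of points with trivial isotropy. For $L\neq1$, the space $X^L$ is therefore the cone on $(G/H)^L$. This is a closed manifold or is empty, and in the second case $X^L$ is the cone point. In both cases $X^L$ is an AR.
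\end{proof}

\section{The Main Theorem}

\begin{theorem}
Let $G$ be a non-trivial compact Lie group, and let $p$ be a prime such that $G$ has an element of order $p$. Then there is an action of $G$ on the Hilbert cube $Q$ with the following properties.
\begin{enumerate}
\item[1.] $\widetilde K^n(Q/G;\mathbb{Z}/p)\cong(\mathbb{Z}/p)^{p-1}$ for every $n$.
\item[2.] $Q/G$ is not contractible, and does not have trivial shape.
\item[3.] $Q/G$ is not an ANR.
\end{enumerate}
\end{theorem}

The theorem bears on one step of~\cite{rosenthal}. It is stated there that the quotient of a contractible compactum by a finite group has trivial reduced Steenrod $K$-homology, and this is deduced from the vanishing of its \v{C}ech cohomology. The deduction is correct in finite dimensions, but not in general (compare~\cite[Section 2, Remark 1]{dfw}). The theorem shows that the statement itself can fail, since by the universal coefficient theorem a compactum with trivial Steenrod $K$-homology has trivial $K$-theory~\cite{kks}. However, the statement is only applied in~\cite{rosenthal} to spaces whose fixed sets are finite unions of contractible fixed sets. Corollary~\ref{steenrod} proves it for those spaces.

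\subsection{A Compactum of Trivial Shape with an Essential Fixed Set}

Let $H$ be a cyclic group of order $p$. By a theorem of Adams~\cite[Theorem 1.7 and Section 12]{adams}, there is a Moore space $M=S^k\cup_pe^{k+1}$, an even integer $d>0$, and a pointed map
\[ v:S^d\wedge M\to M \]
that induces an isomorphism on $\widetilde K^*$. The inverse limit of the suspensions of $v$ is the compactum used by Taylor~\cite{taylor}.

We extend $v$ to an equivariant map that is null-homotopic when the action is forgotten. The device is to combine a smash power with a diagonal. It is familiar from the study of root invariants~\cite{jones, bg}, and the resulting failure of Smith theory for $K$-theory is an instance of the chromatic shift studied in~\cite{bs}.

\begin{prop}\label{compactum}
There is a pointed compactum $V$ with an action of $H$ such that $V$ has trivial shape and $\widetilde K^*(V^H)\cong\widetilde K^*(M)$.
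\end{prop}

\begin{proof}
Let $N=M^{\wedge p}$, with $H$ permuting the factors cyclically. The fixed set $N^H$ is the diagonal copy of $M$. Let $H$ act trivially on spheres, and define $f:S^d\wedge N\to N$ by
\[ f(s\wedge x_1\wedge\dots\wedge x_p)=v(s\wedge x_1)\wedge\dots\wedge v(s\wedge x_p). \]
This map is equivariant, and its restriction to the fixed sets is $v$. It factors as
\[ S^d\wedge N\xrightarrow{\delta\wedge1}(S^d)^{\wedge p}\wedge M^{\wedge p}\cong(S^d\wedge M)^{\wedge p}\xrightarrow{v^{\wedge p}}N, \]
where $\delta:S^d\to S^{dp}$ is the diagonal. Since $d<dp$, the map $\delta$ is null-homotopic as a pointed map. Hence so is $f$.

Let $V$ be the inverse limit of the sequence
\[ N\xleftarrow{f}S^d\wedge N\xleftarrow{1\wedge f}S^{2d}\wedge N\xleftarrow{1\wedge f}\dotsb. \]
The bonding maps are null-homotopic, so $V$ has trivial shape. The fixed set $V^H$ is the inverse limit of
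\[ M\xleftarrow{v}S^d\wedge M\xleftarrow{1\wedge v}S^{2d}\wedge M\xleftarrow{1\wedge v}\dotsb. \]
Each of these maps is an isomorphism on $\widetilde K^*$. Therefore $\widetilde K^*(V^H)\cong\widetilde K^*(M)$.
\end{proof}

\subsection{The Proof}

We first treat the group $H$. Let $\tau$ be a generator, and let $H$ act on $Q^p$ by permuting the factors cyclically. Choose an embedding $e$ of $V$ in $(0,1)^{\infty}\subset Q$. Then
\[ x\mapsto\big(e(x),e(\tau x),\dots,e(\tau^{p-1}x)\big) \]
is an equivariant embedding of $V$ in $Q^p$, all of whose coordinates lie in $(0,1)$. Identify $V$ with its image, and let
\[ Y=Q^p/V, \]
with the induced action of $H$ and with the collapsed point as base point. Since $V$ has trivial shape, (R1) shows that $Y$ is homeomorphic to $Q$.

The fixed set of $Q^p$ is the diagonal $\Delta\cong Q$, and $\Delta\cap V=V^H$. Thus $Y^H=\Delta/V^H$. Since $\Delta$ is contractible,
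\[ \widetilde K^{n+1}(Y^H)\cong\widetilde K^n(V^H)\cong\widetilde K^n(M). \]
These groups are $\mathbb{Z}/p$ for one parity of $n$, and zero for the other. By~\eqref{coeff}, $\widetilde K^n(Y^H;\mathbb{Z}/p)\cong\mathbb{Z}/p$ for every $n$. Now Theorem~\ref{formula} gives
\[ \widetilde K^n(Y/H;\mathbb{Z}/p)\cong(\mathbb{Z}/p)^{p-1}\quad\text{for every } n. \]

Next, regard $H$ as a subgroup of $G$, and let $X$ be the compact AR provided by Lemma~\ref{induce}. Let $G$ act on $X\times Q$ through the first factor. By (R2), this is an action on the Hilbert cube. Its orbit space is $(X/G)\times Q$, which deformation retracts to $Y/H$. This proves the first assertion. The second follows, since a compactum of trivial shape has trivial reduced $K$-theory.

Finally, suppose that the orbit space is an ANR. Then its retract $Y/H$ is a compact ANR, and is homotopy equivalent to a finite complex by (R4). This complex has trivial reduced integral cohomology, by Theorem~\ref{filtration} or~\cite{bredon} as follows. The quotient of a compact Hausdorff space with trivial reduced \v{C}ech cohomology by a finite group again has trivial reduced \v{C}ech cohomology~\cite[Theorem III.7.12]{bredon}, and $Y$ is contractible. By the Atiyah-Hirzebruch spectral sequence, the reduced $K$-theory of the complex is zero. This contradicts the computation above, and the main theorem is proven. \qed

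\section{Jaworowski's Problem}

In Proposition~\ref{compactum}, a map that is null-homotopic remained essential on fixed sets. The inclusion of one representation sphere in the next has the same feature. Without compactness, it can be used to produce a bad orbit space even when every fixed set is an AR.

\begin{theo}\label{jaw}
Let $G$ be a non-trivial compact Lie group. There is a separable, completely metrizable $G$-space $X$, with at most three orbit types, such that $X^L$ is an AR for every closed subgroup $L$, but $X/G$ is not an ANR. In particular, $X$ is not an equivariant ANR. If $G$ has prime order, then $X$ can be taken to be homeomorphic to $\ell_2$, with exactly one fixed point.
\end{theo}

\subsection{The Construction}

Let $H$ be the group of $p$-th roots of unity, acting on the complex Hilbert space $\ell_2$ by scalar multiplication. The unit sphere $S\subset\ell_2$ is an AR on which $H$ acts freely. Let $S^{2j}$ be the unit sphere in $\mathbb{R}\oplus\mathbb{C}^j\subset\mathbb{R}\oplus\ell_2$. Its points are written $u=(u_0;u_1,\dots,u_j)$, and $H$ acts trivially on $u_0$. Consider the telescope
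\[ T=\bigcup_{j\geq0}S^{2j}\times[j,\infty)\subset(\mathbb{R}\oplus\ell_2)\times\mathbb{R}, \]
with the Hilbert space metric $d$. It is a closed subset and a locally finite CW complex. Let $h:T\to[0,\infty)$ be the last coordinate, and let $b=((1;0),0)$ and $b'=((-1;0),0)$ be the two points of height zero. Then $h(x)\leq d(x,b)\leq h(x)+2$.

\begin{lem}\label{contraction}
There is a contraction $\Psi_t$ of $T$ to $b$ that keeps $b$ fixed and satisfies $d(\Psi_t(x),b)\leq d(x,b)+4$ for all $x$ and $t$.
\end{lem}

\begin{proof}
Let $T^{(j)}=h^{-1}[0,j]$. Choose a $(2j+1)$-dimensional hemisphere $D_j\subset S^{2j+2}$ bounded by $S^{2j}$, and put
\[ C_j=T^{(j)}\cup\big(S^{2j}\times[j,j+1]\big)\cup\big(D_j\times\{j+1\}\big). \]
Then $C_j$ is contractible, and $T^{(j)}\subset C_j\subset T^{(j+1)}$. We can therefore construct $\Psi$ on $T^{(j)}\times[0,1]$ by induction on $j$, with values in $C_j$. It satisfies $h(\Psi_t(x))\leq h(x)+2$, which implies the lemma.
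\end{proof}

For $k\geq1$, let $T_k$ be a copy of $T$ with the metric $d/k$. Let $P$ be the wedge of the $T_k$ at $b$. Write $|x|$ for the distance from $x$ to $b$, and let the distance between points $x$ and $x'$ of different summands be $|x|+|x'|$. Then $P$ is a complete separable metric space, and $P-\{b\}$ is an ANR.

Apply $\Psi_t$ in each summand. On $T_k$ we have $|\Psi_t(x)|\leq|x|+4/k$. Given $\epsilon>0$, this shows that points with $|x|<\epsilon/2$ stay within $\epsilon$ of $b$ in all but finitely many summands. In the remaining summands we can use the continuity of $\Psi$. Hence we obtain a continuous contraction of $P$ that keeps $b$ fixed.

Finally, let
\[ Y=\{(x,w)\in P\times\ell_2 \mid \|w\|=|x|\}, \]
with the diagonal action of $H$. This is a complete separable metric space, and its only fixed point is $y_0=(b,0)$.

\begin{lem}\label{isar}
$Y$ is an AR.
\end{lem}

\begin{proof}
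The space $Y-\{y_0\}\cong(P-\{b\})\times S$ is an ANR. The formula
\[ \Phi\big((x,w),t\big)=\Big(\Psi_t(x),\ |\Psi_t(x)|\,\frac{w}{\|w\|}\Big), \]
together with $\Phi(y_0,t)=y_0$, defines a contraction of $Y$ that keeps $y_0$ fixed. Apply Lemma~\ref{point}.
\end{proof}

\subsection{The Orbit Space}

\begin{lem}\label{notlc}
$Y/H$ is not locally contractible at the image of $y_0$.
\end{lem}

\begin{proof}
Let $Z=\{(x,w)\in Y\mid |x|<1\}$. For $k\geq3$, let $b'_k$ be the copy of $b'$ in $T_k$, and let
\[ L_k=\{(b'_k,w)\mid\|w\|=2/k\}\subset Z. \]
Every neighborhood of $y_0$ contains $L_k$ for large $k$. It therefore suffices to show that $L_k/H\to Z/H$ is not null-homotopic.

If $x=(u,h)\in T_k$ and $|x|<1$, then $h<k$, and so $u\in S^{2k}$. Let $O$ be the set of points $(x,w)\in Z$ with $x=(u,h)\in T_k$ and $u_0<0$. Let $D\subset O$ be the subset where $u=(-1;0)$. Then $O$ is open in $Z$, and $D$ is closed in $Z$. The map
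\[ O\to\mathbb{C}^k\times S,\qquad(x,w)\mapsto\big((u_1,\dots,u_k),\,w/\|w\|\big), \]
is equivariant, and $D$ is the inverse image of $0\times S$. Pulling back the Thom class of the vector bundle $(\mathbb{C}^k\times S)/H\to S/H$ gives an element of
\[ H^{2k}\big(O/H,(O-D)/H;\mathbb{Z}\big)\cong H^{2k}\big(Z/H,(Z-D)/H;\mathbb{Z}\big), \]
where the isomorphism is excision in singular cohomology. Let $z$ be its image in $H^{2k}(Z/H;\mathbb{Z})$.

The subspace $L_k/H$ is mapped homeomorphically onto the zero section $S/H$. Thus $z$ restricts on $L_k/H$ to the Euler class of the bundle. Now $S/H$ is a classifying space for $H$, and the Euler class is the $k$-th power of a generator of $H^2(BH;\mathbb{Z})$. This power is not zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{jaw}]
Choose a subgroup $H\leq G$ of prime order, and let $X$ be obtained from $Y$ by Lemma~\ref{induce}. By Lemma~\ref{isar}, every $X^L$ is an AR. The space $Y/H$ is a retract of $X/G$, so $X/G$ is not an ANR by Lemma~\ref{notlc}. Since the orbit space of an equivariant ANR is an ANR~\cite{antonyan}, $X$ is not an equivariant ANR.

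If $G=H$, we can use $Y\times\ell_2$ with the diagonal action instead. It is homeomorphic to $\ell_2$ by (R3), it has exactly one fixed point, and $Y/H$ is a retract of its orbit space.
\end{proof}

The two constructions cannot be combined to refute Anderson's conjecture. Indeed, by Proposition~\ref{free}, the orbit space of an involution of $Q$ with exactly one fixed point is acyclic for every cohomology theory.

\end{document}
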